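\documentclass[a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsthm,amsmath,amssymb,enumerate}
\usepackage[UKenglish]{babel}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ve}{\varepsilon}
\newcommand{\p}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Dis}{Dis}
\DeclareMathOperator{\exc}{exc}

\title{Random triangulations have Euclidean distortion $(\log n)^{1/4+o(1)}$}
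\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
\noindent We show that, with probability tending to one, a uniformly random triangulation of the sphere with $n$ vertices embeds into Hilbert space with distortion $O((\log n)^{1/4}\log\log n)$. The best previous bound was Rao's $O(\sqrt{\log n})$, which holds for all planar graphs. Our exponent matches the lower bound of Miller, Ransford and Yip~\cite{mry} and answers the question they left open.
\end{abstract}

\section{Introduction}
For a finite metric space $(X,d)$, the \emph{Euclidean distortion} $\Dis(X)$ is the least $D$ for which some map $f\colon X\to\ell^2$ satisfies
\[
d(x,y)\le\|f(x)-f(y)\|\le D\,d(x,y)\qquad\text{for all }x,y\in X.
\]
Bourgain~\cite{bourgain85} proved that $\Dis(X)=O(\log n)$ whenever $X$ has $n$ points. For planar graphs Rao~\cite{rao} improved this to $O(\sqrt{\log n})$, and this order is attained by the diamond graphs~\cite{nr}. For trees the worst case is of order $\sqrt{\log\log n}$~\cite{bourgain86,matousek}.

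A standard model of a typical planar geometry is the \emph{uniform triangulation} $\cT_n$, a uniformly random rooted triangulation of the sphere with $n$ vertices (loops and multiple edges allowed), equipped with its graph distance. Le Gall~\cite{legall} showed that, after division of distances by a multiple of $n^{1/4}$, it converges to the \emph{Brownian map}, which is equivalent to the $\sqrt{8/3}$-\emph{Liouville quantum gravity} (LQG) sphere~\cite{lqg2}. Troscheit~\cite{troscheit} proved that the Brownian map is not doubling, and so has no quasisymmetric embedding into a finite-dimensional Euclidean space. Hughes~\cite{hughes} extended this to $\gamma$-LQG for all $\gamma\in(0,2]$.

Embeddings into Hilbert space were taken up by Miller, Ransford and Yip. They found approximate Laakso graphs inside $\cT_n$ and deduced~\cite[Thm~1.1]{mry} that, for each $\delta>0$,
\begin{equation}\label{eq:lower}
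\p\big[\Dis(\cT_n)\ge(\log n)^{1/4-\delta}\big]\to1\qquad\text{as }n\to\infty.
\end{equation}
They left open whether $\Dis(\cT_n)$ grows as fast as Rao's bound allows. We show that it does not, and that $1/4$ is the true exponent:

\begin{theorem}\label{thm:main}
There is a constant $C$ such that
\[
\p\big[\Dis(\cT_n)\le C(\log n)^{1/4}\log\log n\big]\to1\qquad\text{as }n\to\infty.
\]
Hence, by \eqref{eq:lower}, $\log\Dis(\cT_n)/\log\log n\to1/4$ in probability.
\end{theorem}

The proof adapts the scheme of~\cite{hughes}, itself modelled on~\cite{troscheit}: a configuration that has \emph{positive probability} at each scale and can be detected \emph{locally} must, by \emph{independence}, keep recurring. In those papers the recurring configuration obstructs an embedding. Ours obstruct short paths, and this allows an embedding to be built. Using the branching structure of $\cT_n$ as the source of independence, we show that every nearly geodesic path spends almost all its time on a sparse network of geodesics, which we call highways, and away from their forks. This is a quantitative relative of the confluence of geodesics in the Brownian map~\cite{legall_geo,mq}.

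The exponent arises as follows. Rao's embedding has one block of coordinates for each of about $\log n$ scales, and an edge may be stretched by every block. We use a block only off the highways of its scale, and wherever we use it we damp the coarser blocks by a factor $e^{-\ve}$. The squared Lipschitz constant is then about $1/\ve$. Damping shortens distances only where a path can leave the highways at a relative cost of at most $\ve$. Such places have density about $\ve$, so distances shrink by a fraction of about $\ve^2$ per scale, and we can afford $\ve\approx(\log n)^{-1/2}$.

The word `highway' is borrowed from~\cite{afgw}. Coordinates attached to an ordered family of geodesics appear in Matou\v{s}ek's embedding of trees~\cite{matousek} and in~\cite{afgn}. The upper bound in Theorem~\ref{thm:main} does not rely on~\cite{mry}.

\section{Preliminaries}
\subsection{Padded partitions}
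Klein, Plotkin and Rao~\cite{kpr,rao} proved the following, with $c>0$ an absolute constant. For each connected planar graph and each $\rho>0$ there is a random partition of the vertices into sets of diameter less than $\rho$, such that any given ball of radius $c\rho$ lies in one part with probability at least $1/2$. Discard each part independently with probability $1/2$, and let $\varphi_\rho$ be the distance to the union of the discarded parts, truncated at $\rho$. This is a random non-negative $1$-Lipschitz function, and
\begin{equation}\label{eq:rao}
\p[\varphi_\rho(x)\ge c\rho,\ \varphi_\rho(y)=0]\ge1/8\qquad\text{whenever }d(x,y)\ge\rho.
\end{equation}

\subsection{Uniform triangulations}
Let $\TT_n$ be the set of rooted triangulations with $n\ge3$ vertices. Each has $2n-4$ faces and $6n-12$ oriented edges, and~\cite[\S2.1]{clg}
\begin{equation}\label{eq:count}
|\TT_n|\asymp n^{-5/2}(12\sqrt3)^n.
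\end{equation}
The law of $\cT_n$ is invariant under re-rooting at a uniform oriented edge. With distances divided by $n^{1/4}$ and the uniform measure on vertices, $\cT_n$ converges in law in the Gromov--Hausdorff--Prokhorov sense to a multiple of the Brownian map (\cite{legall} and~\cite[Appendix~A1, Thm~6]{clg}). The limit is almost surely homeomorphic to the sphere~\cite{lgp}, and its measure has full support.

The bijection of~\cite{bdg} encodes a triangulation with a marked vertex $u$ by a tree called a \emph{mobile}. Its labelled vertices are the vertices $x\ne u$, with labels $d(u,x)$. Give weight $\tau$ to each face and $\zeta_i$ to each vertex labelled $i$. The generating functions of rooted mobiles and half-mobiles with root label $i$ are then the least non-negative solution of
\begin{equation}\label{eq:mobile}
\sR_i=\zeta_i+\tau\sR_i(\sS_{i-1}+\sS_i)\quad(i\ge1),\qquad
\sS_i=\tau(\sS_i^2+\sR_i+\sR_{i+1})\quad(i\ge0),
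\end{equation}
where $\sR_0=0$. (See~\cite{bdg,bg} and~\cite[\S2]{guitter}, where $\zeta_i=1$. Labelled vertices enter the decomposition only through the constant term, which counts the one-vertex mobile.) The series $\sR_1-\zeta_1$ counts triangulations rooted on an edge that starts at $u$ and is not a loop.

\subsection{The skeleton decomposition}\label{sec:skeleton}
We recall Krikun's decomposition~\cite{krikun} in the form given in~\cite[\S2.2]{clg}, numbering the cycles in the opposite order. Let $T\in\TT_n$ have root vertex $u$, let $v\ne u$, and put $L=d(u,v)$. Open the root edge into a $2$-gon and insert in it a loop at $u$. Then choose, by a fixed rule, an edge from $v$ to a vertex closer to $u$, open it likewise and insert a loop at $v$. The result $\Delta(T,v)$ is a triangulation of the cylinder of height $L$~\cite[Def.~1]{clg}, bounded by the two loops. It has the same vertices and distances as $T$, and it determines $(T,v)$. For an arbitrary pair $u\ne v$ we first re-root $T$ at some edge out of $u$.

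The boundaries of the hulls of the balls about $u$ are disjoint simple cycles $\cC_0,\dots,\cC_L$, where $\cC_0$ and $\cC_L$ are the loops at $v$ and $u$. Every path from $v$ to $u$ meets $\cC_t$, and all vertices of $\cC_t$ are at distance $L-t$ from $u$. The region between two of the cycles is a \textbf{layer}. For $t<L$, each edge $e$ of $\cC_t$ has as its \textbf{children} some number $c_e\ge0$ of consecutive edges of $\cC_{t+1}$. The layer between $\cC_t$ and $\cC_{t+1}$ consists of one triangle and one triangulation of the $(c_e+2)$-gon, the \textbf{slot} of $e$, for each such $e$. Thus $\Delta(T,v)$ is encoded injectively by a plane tree decorated with slots, whose generation $t$ is the edge set of $\cC_t$.

Each vertex $x\in\cC_g$ has a \textbf{leftmost geodesic} $(\Gamma_x(t))_{g\le t\le L}$ to $u$, with $\Gamma_x(t)\in\cC_t$. Two leftmost geodesics coincide from their first meeting onwards. An \textbf{arc} $I$ of $\cC_g$ is a positively oriented path along $\cC_g$ that repeats no edge. It may be a single vertex or the whole cycle, and $|I|$ denotes its number of edges. If $I$ runs from $x$ to $y$, the descendants of its edges in $\cC_{g+h}$ form an arc from $\Gamma_x(g+h)$ to $\Gamma_y(g+h)$. Call an edge \textbf{$h$-tall} if it has descendants $h$ generations later. If $I$ has no $h$-tall edge, the leftmost geodesics from its vertices all merge within $h$ steps, so $I$ has diameter at most $2h$.

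The \textbf{$h$-strip} of $I$ is the region bounded by $I$, by its descendant arc in $\cC_{g+h}$ (the \textbf{bottom}), and by the first $h$ steps of $\Gamma_x$ and $\Gamma_y$ (the \textbf{sides}). It is determined by the first $h$ generations of the decorated trees of the edges of $I$. We view strips in the universal cover of the layer, which consists of the strips of single edges glued along their sides.

Let $Z(p)$ be the sum of $(12\sqrt3)^{-\#\text{inner vertices}}$ over triangulations of the $p$-gon. Normalizing these weights gives the \emph{Boltzmann law}. Let $\mu$ be the law of a Galton--Watson tree with offspring distribution $\theta(k)=12^{-k}Z(k+2)/\sqrt3$, decorated with independent Boltzmann slots. By~\cite[\S2]{clg}, $\theta$ has mean $1$ and
\begin{equation}\label{eq:tall}
\mu[\text{the root is $h$-tall}]=(h+1)^{-2}.
\end{equation}
The notions above make sense under $\mu$ for as long as the tree survives. Let $\cF_g$ be generated by the layer between $\cC_0$ and $\cC_g$. Given $\cF_g$, the decorated trees of the edges of $\cC_g$ are independent with law $\mu$.

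For $\Delta=\Delta(T,v)$, let $E_\Delta$ be the event that the first $L$ generations encode $\Delta$ and the single edge of generation $L$ is childless. These events are disjoint. If $F$ is the number of edges in $\cC_0,\dots,\cC_{L-1}$, then $\sum_ec_e=F$ and the slots have $n-1-F$ inner vertices in total. Hence, by \eqref{eq:count},
\begin{equation}\label{eq:transfer}
\mu[E_\Delta]=\tfrac34(12\sqrt3)^{1-n}\asymp n^{-5/2}/|\TT_n|.
\end{equation}
Call an event \textbf{negligible} if its $\mu$-probability is $O(n^{-4})$. By \eqref{eq:transfer} and a union bound over root edges, with probability $1-O(n^{-1/2})$ no pair $u\ne v$ in $\cT_n$ has $E_\Delta$ contained in a given negligible event.

Finally, gluing the strips of a two-sided sequence of independent samples from $\mu$ gives the \emph{lower half-plane triangulation}, with boundary vertices $(j,0)$, $j\in\mathbb Z$. By~\cite[Prop.~15]{clg}, there is an integer $K_0$ such that in this map, for every integer $r\ge1$,
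\begin{equation}\label{eq:clg}
\p\Big[\min_{|j|\ge K_0r^2}d\big((0,0),(j,0)\big)\ge r\Big]\ge\frac12.
\end{equation}

\subsection{Notation}
Balls $B(x,r)$ are closed. A path $Q=(Q_0,\dots,Q_k)$ has length $|Q|=k$ and \textbf{excess} $\exc(Q)=k-d(Q_0,Q_k)$. Its vertices are always counted with multiplicity. Throughout, $n$ is large and
\[
N=\lceil\log n\rceil,\qquad\Lambda=\log N,\qquad m=\lceil\sqrt N\,\rceil,\qquad\ve=\frac1{\Lambda\sqrt N}.
\]
A \textbf{scale} is an integer $k$ with $0\le k\le\log_2n+m$; there are at most $2N$ scales. The letters $c,C$ denote positive constants that may change from line to line. `With high probability' means with probability tending to $1$ as $n\to\infty$.

\section{Planar graphs with highways}
We first give a deterministic condition under which a planar graph has small distortion.

\begin{definition}[Highways]
A \textbf{highway system} in a graph is a finite ordered list of geodesics, called \textbf{highways}. A vertex $z$ is \textbf{$r$-smooth} if some highway meets $B(z,70r)$ and the first highway in the list to do so also meets $B(z,r)$.
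\end{definition}

\begin{proposition}\label{prop:criterion}
Fix $A\ge1$. Let $G$ be a connected planar graph with $n$ vertices and a highway system, and let $M$ be an integer with $\log_2N\le M\le A\Lambda$. Suppose that, for every scale $k>m$ and every path $Q$ of length at most $R=2^{k+M}$,
\begin{equation}\label{eq:hyp}
\#\{i:Q_i\text{ is not $2^k$-smooth}\}\le A\Lambda^3\ve R+\exc(Q)/\ve.
\end{equation}
Then $\Dis(G)\le CN^{1/4}\Lambda$, where $C$ depends only on $A$.
\end{proposition}

We work under these assumptions for the rest of the section. Call a scale $k$ \textbf{free} if $k\le m$ or $m$ divides $k$; there are $O(\sqrt N)$ free scales. For free $k$ set $S_k=\emptyset$ and $a_k=0$. For other $k$ let $S_k$ be the set of $2^k$-smooth vertices and set $a_k(z)=\min\{1,2^{-k}d(z,S_k)\}$. We use the convention $d(z,\emptyset)=\infty$. The damping factors are
\[
W_k(z)=\exp\Big(-\ve\sum_{l<k,\ l\equiv k\ (\mathrm{mod}\ 2M)}a_l(z)\Big).
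\]
For a function $W$, the $W$-length of $Q$ is $\sum_{i<|Q|}W(Q_i)$. Damping costs only a constant factor in large distances:

\begin{lemma}\label{lem:damp}
There is $c_0=c_0(A)>0$ such that a path whose endpoints are at distance $D\ge2^{k-2m}$ has $W_k$-length at least $c_0D$.
\end{lemma}
\begin{proof}
All scales in this proof are congruent to $k$ modulo $2M$. For $l\le k$ put $U_l=\exp(-\ve\sum_{l\le i<k}a_i)$, and let $D_l$ be the least $U_l$-length of a path with the given endpoints. Then $D_k=D$, and $U_l=W_k$ for the smallest $l$.

We compare $D_{l+2M}$ with $D_l$. They are equal if $l$ is free. We always have $D_{l+2M}\le e^\ve D_l$, and we use this bound for the at most $2m$ values of $l$ with $l+M>k-2m$. These contribute a bounded factor in total.

For any other $l$ we have $R:=2^{l+M}\le D$, so a path attaining $D_l$ can be cut into pieces with lengths in $[R/2,R]$. Let $Q$ be one piece, and let $\ell$ be its $e^{-\ve a_l}$-length. Since $a_l$ vanishes on $S_l$, \eqref{eq:hyp} gives
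\[
\ell\ge|Q|-A\Lambda^3\ve^2R-\exc(Q)=d(Q_0,Q_{|Q|})-A\Lambda R/N.
\]
Also $R\le2|Q|\le4\ell$, so $d(Q_0,Q_{|Q|})\le(1+4A\Lambda/N)\ell$. As $a_i$ is $2^{-i}$-Lipschitz, on $B(Q_0,R)$ the function $\log U_{l+2M}$ differs from its value at $Q_0$ by at most $2\ve2^{-M}\le1/N$. Replacing each piece by a geodesic therefore shows that
\[
D_{l+2M}\le e^{2/N}(1+4A\Lambda/N)D_l.
\]
There are $O(N/\Lambda)$ values of $l$, so the product of these factors is bounded.
\end{proof}

Next we separate all pairs of vertices by functions that vanish near the smooth vertices of their own scale.

\begin{lemma}\label{lem:coords}
For each scale $k$ there is a finite family $(f_\omega)_{\omega\in\Omega_k}$ of non-negative $1$-Lipschitz functions, and a measure $\nu_k$ on $\Omega_k$, such that:
\begin{enumerate}[(i)]
\item $f_\omega(z)=0$ whenever $d(z,S_k)\le2^k$;
\item $\nu_k\{\omega:f_\omega(z)>0\}\le C$ for every $z$;
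\item for all $x\ne y$ there is a scale $k$ with $2^k\le2^md(x,y)$ and $\int|f_\omega(x)-f_\omega(y)|^2\,d\nu_k\ge c\,d(x,y)^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $r_k=2^k$. There are two kinds of function at scale $k$. The first is
\[
\min\{\varphi_{r_k/32},\ (d(\cdot,S_k)-r_k)_+\},
\]
weighted by the law of $\varphi_{r_k/32}$. For the second, used when $k\ge4$, mark the endpoints and every $(r_k/16)$th vertex of each highway $P$. Call a mark $q$ of $P$ \emph{active} if $d(q,S_k)\ge3r_k/2$ and $P$ is the first highway meeting $B(q,r_k)$. Each active mark contributes $f_q=(r_k/2-d(\cdot,q))_+$ with weight $1$.

Property (i) is immediate. If $f_q(z)$ and $f_{q'}(z)$ are positive then $d(q,q')<r_k$, so the two active marks belong to the same highway. A highway is a geodesic, so it has boundedly many marks in $B(z,r_k)$. This proves (ii).

For (iii), put $D=d(x,y)$. By \eqref{eq:rao}, the first kind of function contributes at least $cr_k^2$ to the integral if
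\begin{equation}\label{eq:first}
D\ge r_k/32\quad\text{and}\quad\max\{d(x,S_k),d(y,S_k)\}\ge2r_k.
\end{equation}
If $D<32$, take $k=0$. Otherwise choose $j$ with $32r_j\le D<64r_j$. By \eqref{eq:first} we may assume that $d(x,S_j)$ and $d(y,S_j)$ are less than $2r_j$. Let $k>j$ be least with $d(x,S_k)\ge2r_k$. The free scales ensure that $k\le j+m$. If $k\le j+10$ then \eqref{eq:first} holds, so assume $k>j+10$.

If $d(z,S_l)<2r_l$, then by the definition of smoothness the first highway meeting $B(z,\rho)$ exists and is the same for all $\rho\in[3r_l,68r_l]$. Apply this to $x$ for $j\le l<k$. The ranges overlap, so a single highway $P$ is the first to meet $B(x,\rho)$ for all $\rho\in[3r_j,34r_k]$. Apply it also to $y$ with $l=j$, obtaining a highway $P'$. Since $B(y,3r_j)\subseteq B(x,68r_j)$ and $B(x,3r_j)\subseteq B(y,68r_j)$, neither of $P,P'$ precedes the other, so $P'=P$.

Choose $x',y'\in P$ within $3r_j$ of $x,y$, so that $d(x',y')\le70r_j<r_k/16$. Choose a mark $q$ of $P$ within $r_k/16$ of $x'$ such that $x'$ lies weakly between $q$ and $y'$. Then $d(q,x)\le r_k/8$, so $q$ is active, and $f_q(x')-f_q(y')=d(x',y')$. Hence $|f_q(x)-f_q(y)|\ge D-12r_j\ge D/2$.
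\end{proof}

\begin{proof}[Proof of Prop.~\ref{prop:criterion}]
For free $k$ and $\omega\in\Omega_k$ put $\tilde f_\omega=f_\omega$. For other $k$ we use McShane's formula: let $\tilde f_\omega(z)$ be the minimum, over paths $Q$ starting at $z$, of
\[
f_\omega(Q_{|Q|})+c_0^{-1}\cdot(\text{$W_k$-length of }Q).
\]
By Lemma~\ref{lem:damp} and the Lipschitz property of $f_\omega$,
\[
\max\{0,f_\omega-2^{k-2m}\}\le\tilde f_\omega\le f_\omega.
\]
Let $F(z)=(\tilde f_\omega(z))_{k,\omega}\in\bigoplus_kL^2(\nu_k)$. Parts (ii) and (iii) of Lemma~\ref{lem:coords} give
\[
\|F(x)-F(y)\|\ge(c-C2^{-m})\,d(x,y).
\]

Now let $z,z'$ be adjacent and let $k$ not be free. Then $\tilde f_\omega(z)-\tilde f_\omega(z')\le W_k(z)/c_0$. If the left side is positive then $f_\omega(z)>0$, and so $a_k(z)=1$ by (i). Using (ii), and the same bound with $z,z'$ exchanged, we get
\[
\|F(z)-F(z')\|^2\le C\sqrt N+C\max_x\sum_kW_k(x)^2\,\one\{a_k(x)=1\}.
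\]
Within a residue class modulo $2M$, the $i$th scale with $a_k(x)=1$ has $W_k(x)\le e^{-\ve(i-1)}$. The sum is therefore at most $CM/\ve\le C\Lambda^2\sqrt N$, and $F$ is $CN^{1/4}\Lambda$-Lipschitz.
\end{proof}

\begin{remark}
With $p$th powers in place of squares, the same proof embeds $G$ into $\ell^p$, $2\le p<\infty$, with distortion $O(N^{1/(2p)}\Lambda^{2/p})$.
\end{remark}

\section{Proof of Theorem \ref{thm:main}}
We must construct a highway system in $\cT_n$ that satisfies \eqref{eq:hyp}. We first exhibit three local configurations, each of which has positive probability among order $h^2$ consecutive edges of a cycle, uniformly in $h$. \emph{Fat} edges give lower bounds on volumes. \emph{Barriers} stop a nearly geodesic path from drifting sideways, and \emph{holes} stop the set of its possible positions from staying large. A supermartingale then shows that such a path rarely switches between leftmost geodesics, so these can serve as highways.

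\subsection{Three local configurations}
In the following definition, distances are measured within the strip, and $c_1\in(0,1)$ is a small constant fixed by Lemma~\ref{lem:local}.

\begin{definition}
An arc is an \textbf{$h$-barrier} if the two sides of its $h$-strip are at distance more than $2h$. An \textbf{$h$-hole} of an edge is a subpath of the bottom of its $h$-strip that has at least $c_1h^2$ edges and is at distance more than $2h$ from the sides. An edge is \textbf{$h$-fat} if its $h$-strip has at least $c_1h^4$ vertices whose distance from the sides lies in $[1,h]$.
\end{definition}

Consider a path of length at most $2h$ in the layer between $\cC_g$ and $\cC_{g+h}$. It cannot cross the strip of an $h$-barrier of $\cC_g$. If it starts on $\cC_g$, it also cannot reach an $h$-hole of an edge of $\cC_g$, since it would have to travel there from a side of that edge's strip.

\begin{lemma}\label{lem:local}
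There are constants $K,h_0\in\mathbb N$ and $c_1\in(0,1)$ such that:
\begin{enumerate}[(i)]
\item for $h\ge1$, a sequence of $Kh^2$ independent samples from $\mu$ forms an $h$-barrier with probability at least $1/2$;
\item for $h\ge h_0$, the root is $h$-fat with $\mu$-probability at least $c_1h^{-2}$;
\item for $h\ge h_0$, the root has an $h$-hole with $\mu$-probability at least $c_1h^{-2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
\textbf{(i)} If an arc is not an $h$-barrier, its endpoints are within distance $4h$ in its strip. Apply \eqref{eq:clg} with $r=5h$, and take $K=25K_0$.

\textbf{(ii)} By the scaling limit there is $\alpha>0$ such that, for large $h$ and $\alpha h^4/2\le n\le\alpha h^4$, at least half of the $T\in\TT_n$ have diameter less than $h$. Take such a $T$ and any non-root vertex $v$. On $E_{\Delta(T,v)}$, the $h$-strip of the root contains $\Delta(T,v)$ cut open along $\Gamma_v$. At least $n-h$ vertices lie off $\Gamma_v$, and a geodesic from any of them to $v$ reaches $\Gamma_v$ within $h$ steps. So the root is $h$-fat if $c_1$ is small. By \eqref{eq:transfer}, these disjoint events have total probability at least $c\sum_nn\cdot n^{-5/2}\ge ch^{-2}$.

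\textbf{(iii)} Call a pair $(u,v)$ \emph{$h$-wide} if $L>2h$ and $\cC_h$ contains a vertex at distance more than $10h$ from $v$. We claim that there are $\alpha,p>0$ such that, for large $n$, with probability at least $p$, the map $\cT_n$ has at least $pn^2$ pairs that are $h$-wide for all integers $h\in[\alpha n^{1/4},2\alpha n^{1/4}]$.

Couple the rescaled maps so that they converge almost surely to their limit $(X,D)$. Take $u_*\in X$, some $b>0$ with $\{D(u_*,\cdot)>b\}\ne\emptyset$, and a component $O$ of this set. No single point separates a sphere, so $\partial O$ contains two distinct points $y_1,y_2$. Both are at distance $b$ from $u_*$. Choose a rational $\alpha>0$ with $100\alpha<\min\{b,D(y_1,y_2)\}$. Choose $v_*,y_*\in O$ within $\alpha/10$ of $y_1,y_2$ respectively, and join them by a path in $O$. Approximate this path and the points $u_*,v_*,y_*$ by a path and vertices $u_n,v_n,y_n$ in $\cT_n$.

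In this paragraph all distances, including $h$, are divided by $n^{1/4}$. Let $u,v$ be any vertices within $\alpha/10$ of $u_n,v_n$. Up to errors $o(1)$, we have $b-\alpha/5\le L\le b+3\alpha/10$ and $d(u,y_n)\le b+\alpha/5$, and some path from $v$ to $y_n$ stays at distance at least $b-\alpha/5$ from $u$. For $h\in[\alpha,2\alpha]$ this path avoids $\cC_h$, which is at distance $L-h$ from $u$. A geodesic from $y_n$ to $u$ must therefore meet $\cC_h$, and it does so within distance $3\alpha$ of $y_n$. The meeting point is at distance more than $90\alpha$ from $v$, so $(u,v)$ is wide. Since the limit measure has full support, such pairs make up a proportion of all pairs that is bounded below as $n\to\infty$. There are only countably many choices for $\alpha$ and for a rational lower bound on this proportion, so the claim follows.

Every vertex is the origin of at least one of the $6n-12$ oriented edges. So for large $h$, and $n$ with $\alpha n^{1/4}\le h\le2\alpha n^{1/4}$, there are at least $cn|\TT_n|$ pairs $(T,v)$ in which the root vertex and $v$ are $h$-wide. Summing \eqref{eq:transfer} over these $n$, the union $E$ of the corresponding events $E_\Delta$ satisfies $\mu[E]\ge c_2h^{-2}$ for some $c_2>0$.

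Put $k=2\lceil c_1h^2\rceil$. Let $E'$ be the event that $\cC_h$ either has at most $k$ edges and one of them is $h$-tall, or has two $h$-tall edges within $k$ places of each other. By \eqref{eq:tall} and criticality,
\[
\mu[E']\le h^{-2}\cdot kh^{-2}+\E|\cC_h|\cdot kh^{-4}=2kh^{-4},
\]
which is at most $c_2h^{-2}/2$ if $c_1$ is small and $h$ is large. On $E\setminus E'$, take $x\in\cC_h$ with $d(v,x)>10h$. As $L>2h$, the cycle $\cC_h$ has an $h$-tall edge, and so it has more than $k$ edges. One of the two arcs of $k/2$ edges with $x$ as an endpoint has no $h$-tall edge. This arc lies in $B(x,2h)$, so it is at distance more than $7h$ from the first $h$ steps of $\Gamma_v$. Cutting along $\Gamma_v$ and restricting to the strip can only increase distances, so the arc is an $h$-hole of the root.
\end{proof}

\subsection{Packing and merging estimates}
Since the Brownian map is not doubling~\cite{troscheit,hughes}, the doubling constant of $\cT_n$ is not bounded. A polylogarithmic bound will be enough for us.

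\begin{proposition}\label{prop:packing}
With high probability, for all $1\le r\le R$, a set of vertices of $\cT_n$ that lies in a ball of radius $R$ and has pairwise distances at least $r$ has at most $CN^9(R/r)^4$ elements.
\end{proposition}
\begin{proof}
The balls of radius $r/3$ about such vertices are disjoint. So it suffices to show that, with high probability, $|B(v,r)|\le CNr^4$ for all $v$ and $r\ge1$, and $|B(v,r)|\ge cr^4/N^8$ whenever some vertex $u$ has $d(u,v)\ge r$.

\emph{Upper bound.} Fix an integer $1\le r\le n$. Put $b=1/2000$, $\tau^2=1/(12\sqrt3)$ and
\[
Y_i=b\,r^{-4}(2r-i)_+^2,\qquad\zeta_i=1+\tfrac14b\,r^{-4}\one\{i\le r\}.
\]
We check that a non-negative supersolution of \eqref{eq:mobile} is given by
\[
\tau\sS_i=\frac12-\frac1{2\sqrt3}-\frac{Y_i}{\sqrt3},\qquad\sR_i=\frac{\sqrt3\,\zeta_i}{1+Y_{i-1}+Y_i}\qquad(i\ge0).
\]
(Taking $\sR_0>0$ only increases the right-hand sides.) The first equation holds exactly. For the second, $12(\tau\sS_i-\tau^2\sS_i^2)=2-4Y_i-4Y_i^2$, while $(1+y)^{-1}\le1-y+y^2$ gives
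\[
12\tau^2(\sR_i+\sR_{i+1})\le2+2(\zeta_i-1)-(Y_{i-1}+2Y_i+Y_{i+1})+8Y_{i-1}^2.
\]
So it is enough that $Y_{i-1}-2Y_i+Y_{i+1}\ge12Y_{i-1}^2+2(\zeta_i-1)$. Both sides vanish for $i>2r$. For $0\le i\le2r$, the left side is at least $br^{-4}$ and the right side is at most $(972b^2+b/2)r^{-4}\le br^{-4}$.

The least solution therefore has $\sR_1\le2$. Every vertex has an incident edge that is not a loop, so \eqref{eq:count} and re-rooting give
\[
\E\sum_{v\in\cT_n}\big(1+\tfrac14br^{-4}\big)^{|B(v,r)|-1}\le Cn^{7/2}.
\]
Markov's inequality and a union bound over $r$ give the upper bound.

\emph{Lower bound.} Put $h=\lfloor r/(2N^2)\rfloor$. The bound is trivial if $h<h_0$. Otherwise, for each $g=0,h,\dots,(N^2-1)h$, scan the edges of $\cC_g$ in order from $\Gamma_v(g)$ and stop at the first that is $h$-tall or $h$-fat. The outcome is $\cF_{g+h}$-measurable. By \eqref{eq:tall} and Lemma~\ref{lem:local}(ii), given $\cF_g$ the scan stops at an edge that is not fat with probability at most $1/(1+c_1)$. The event that, for some $h\le n$, all $N^2$ scans do so is thus negligible.

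If $L\ge r$ then every scan stops, and so one of them stops at a fat edge. The edges scanned before it are not tall, so it starts within $2h$ of $\Gamma_v(g)$. Hence at least $c_1h^4$ vertices lie within $g+4h+1\le r$ of $v$.
\end{proof}

\begin{lemma}\label{lem:regular}
With high probability, the following hold for all $u\ne v$ in $\cT_n$ and all integers $g\ge0$, $h\ge1$.
\begin{enumerate}[(i)]
\item If $g+h\le L$, every arc of $\cC_g$ with at least $N^2h^2$ edges contains an $h$-barrier.
\item If $g+h\le L$, at most $N^2(L/h)^2$ edges of $\cC_g$ are $h$-tall.
\item Any two leftmost geodesics $\Gamma,\Gamma'$ satisfy $0<d(\Gamma(t),\Gamma'(t))\le h$ for at most $ChN^3$ values of $t$.
\end{enumerate}
\end{lemma}
\begin{proof}
Only $g,h\le n$ and cycles with at most $n$ edges are relevant. So each union bound below has polynomially many terms, and a bound $e^{-cN^2}$ for each term gives a negligible event.

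\textbf{(i)} By Lemma~\ref{lem:local}(i), a given arc fails with probability at most $2^{-\lfloor N^2/K\rfloor}$.

\textbf{(ii)} Fix $h\le\ell\le n$. Given which edges of $\cC_g$ are $h$-tall, each of them is $(\ell+1)$-tall independently with probability at least $h^2/(9\ell^2)$. So the probability that there are more than $N^2(\ell/h)^2$ of them and the tree has height $\ell$ is at most $e^{-N^2/9}$.

\textbf{(iii)} By \eqref{eq:tall}, an arc with at most $k^2$ edges has no $k$-tall edge with probability at least $1/e$. Apply this at successive stopping times at least $k$ apart. Outside a negligible event, we find that for every arc and every $k$, the number of its descendants lies in $[1,k^2]$ in at most $kN^2$ generations.

Now suppose that $0<d(\Gamma(t),\Gamma'(t))\le h$. Discarding $4h$ values of $t$, we may assume that both geodesics are defined on $[t-2h,t+2h]$. A shortest path from $\Gamma(t)$ to $\Gamma'(t)$ stays in the layer between $\cC_{t-2h}$ and $\cC_{t+2h}$. So one of the two arcs between the distinct vertices $\Gamma(t-2h)$ and $\Gamma'(t-2h)$ contains no $4h$-barrier. By (i), its number of edges lies in $[1,(4hN)^2]$. As $t$ varies, these arcs are the descendants of two fixed arcs, so the previous paragraph applies with $k=4hN$.
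\end{proof}

\subsection{Paths of small excess}
For a path $Q$ from $v$ to $u$ and $0\le t\le L$, let $Q[t]$ be its first vertex at distance $L-t$ from $u$. This is its first visit to $\cC_t$, because vertices strictly on the side of $\cC_t$ containing $v$ are further from $u$. Exactly $\exc(Q)$ vertices of $Q$ are not among these $L+1$ first visits; we call them \textbf{surplus} vertices. The next proposition is the main estimate.

\begin{proposition}\label{prop:switch}
With high probability, the following holds for all $u\ne v$ in $\cT_n$, all paths $Q$ from $v$ to $u$, and all powers of two $s\ge N$ and $\eta\in[1/s,1]$:
\[
\#\big\{t\in[2s,L]:\Gamma_{Q[t-2s]}(t)\ne\Gamma_{Q[t-s]}(t)\big\}\le C\Big(\eta L+\frac{\log(N/\eta)}{\eta}\exc(Q)+sN\Big).
\]
\end{proposition}
\begin{proof}
We may assume $s\le n$. Put $w=2s$ and $\delta=\eta s$. Working under $\mu$, we first define a weighted family of sequences of arcs, without reference to $Q$, and bound its total weight. We then show that every $Q$ follows one of these sequences.

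\emph{Step 1: widening an arc.} Let $I$ be an $\cF_g$-measurable arc of $\cC_g$. Append to its end successive groups of $K\delta^2$ edges, stopping after the first group that is a $\delta$-barrier. Then do the same at its beginning. If too few edges remain to form a required group, take the whole cycle, started at the beginning of $I$. Call the resulting arc $I^+$, and let $\Phi(I)$ be its descendant arc in $\cC_{g+\delta}$. Then $\Phi(I)$ is $\cF_{g+\delta}$-measurable. Any path of length at most $2\delta$ from $I$ to $\cC_{g+\delta}$, in the layer between $\cC_g$ and $\cC_{g+\delta}$, ends in $\Phi(I)$.

Whether an edge belongs to $I^+$ is decided without looking at its own tree. By criticality and Lemma~\ref{lem:local}(i), it follows that
\begin{equation}\label{eq:wald}
\E\big[|\Phi(I)|\,\big|\,\cF_g\big]=\E\big[|I^+|\,\big|\,\cF_g\big]\le|I|+4K\delta^2.
\end{equation}

\emph{Step 2: moves.} We define two kinds of weighted move from $I$ to an arc of $\cC_{g+w}$. Both are $\cF_{g+w}$-measurable, and there are no moves if the tree dies before generation $g+w$. Write $x=|I|/w^2$ and $\kappa=c_1^2/2$. Define $\psi(I)=1+b|I|/w^2$, where $b=6/\kappa$. All expectations in this step are conditional on $\cF_g$.

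The arc $\Phi^{w/\delta}(I)$ contains the descendants of $I$. For each edge of $I$ that has a $w$-hole, delete from this arc the edges and inner vertices of one such hole. If $H$ holes are deleted then $H+1$ arcs remain, and an \emph{ordinary move} goes to any one of them. Let $V$ be the event that $\Phi^{s/\delta}(I)$ has an $s$-tall edge. Each ordinary move has weight $1+\kappa\one_V$.

An edge with a $w$-hole is $w$-tall, so \eqref{eq:tall} and \eqref{eq:wald} give $\E H\le x$ and $\mu[V\mid\cF_g]\le4x+C\eta$. By \eqref{eq:wald} and Lemma~\ref{lem:local}(iii), the remaining arcs have at most $((1-2\kappa)x+C\eta)w^2$ edges in total, in expectation. So the expected sum over ordinary moves of the weight times the value of $\psi$ at the destination is at most
\begin{align*}
&1+\kappa(4x+C\eta)+(1+\kappa)\big(x+b(1-2\kappa)x+Cb\eta\big)\\
&\qquad\le1+(6+b-b\kappa)x+C\eta=\psi(I)+C\eta.
\end{align*}

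For the second kind of move, cut $\cC_{g+w}$ into consecutive arcs of $w^2$ edges, called \emph{cells}, the last of which may be shorter. For each vertex $z$ in the set $\{\Gamma_y(g+w):y\in I\}$, rank the cells by their distance from $z$ in the layer between $\cC_0$ and $\cC_{g+w}$, breaking ties by a fixed rule. For each such $z$ and each $k$, a \emph{jump} goes to the $k$th cell and has weight $\eta/k^2$. The number of vertices $z$ exceeds the number of $w$-tall edges of $I$ by at most one, so its mean is at most $1+x\le\psi(I)$. Cells have $\psi\le1+b$, so jumps add at most $C\eta\psi(I)$ to the expected sum.

\emph{Step 3: the supermartingale.} Fix an offset $0\le g_0<w$. An \emph{itinerary} starts from one of the first $n$ vertices of $\cC_{g_0}$, regarded as an arc, and makes a sequence of moves. Its weight is the product of their weights. Let $X_i$ be the sum, over itineraries with $i$ moves, of the weight times the value of $\psi$ at the last arc. Then $X_0\le n$, and Step~2 shows that $(1+C\eta)^{-i}X_i$ is a non-negative supermartingale for $(\cF_{g_0+iw})_{i\ge0}$. By the maximal inequality and a union bound over $s,\eta,g_0$, outside a negligible event
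\begin{equation}\label{eq:weight}
\text{every itinerary with $i$ moves has weight at most }n^{10}e^{C\eta i}.
\end{equation}
From now on we work in $\cT_n$. We assume \eqref{eq:weight} for all pairs $u\ne v$, together with the conclusions of Prop.~\ref{prop:packing} and Lemma~\ref{lem:regular}.

\emph{Step 4: the cost of a jump.} Suppose $g+2w\le L$ and $\ell\ge w$. We claim that a ball of radius $\ell$ meets at most $N^{12}(\ell/w)^4$ cells of $\cC_{g+w}$. If it meets $k$ cells, we can choose $\lfloor k/(N^2+2)\rfloor$ vertices of this cycle in the ball such that cyclically consecutive ones are at least $N^2w^2$ edges apart. Consecutive ones are then separated by $w$-barriers. Follow their leftmost geodesics for $s$ steps. A path of length less than $s$ between two of the resulting vertices would stay in the layer between $\cC_{g+w}$ and $\cC_{g+2w}$, and would cross a barrier. So these vertices are at pairwise distances at least $s$, and the claim follows from Prop.~\ref{prop:packing}.

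\emph{Step 5: following $Q$.} Call $t$ a \emph{cut time} if every vertex of $Q$ after $Q[t]$ is at distance less than $L-t$ from $u$. If $t$ is not a cut time, there is a surplus vertex at distance exactly $L-t$ from $u$. So at most $\exc(Q)$ times are not cut times.

For $0\le g\le L-2w$, let $e_g$ be the number of surplus vertices between $Q[g]$ and $Q[g+w]$. Call $g$ \emph{regular} if $e_g\le\delta$ and $g,g+\delta,\dots,g+w-\delta$ are all cut times. Since $\sum_ge_g\le w\exc(Q)$, each of the two conditions fails for at most $(w/\delta)\exc(Q)$ values of $g$. Thus
\begin{equation}\label{eq:irregular}
\#\{g:g\text{ is irregular}\}\le4\exc(Q)/\eta.
\end{equation}

For each offset $g_0\le L-2w$ we build an itinerary whose arc $I$ in generation $g$ contains $Q[g]$. It starts from $Q[g_0]$ and makes a move from generation $g$ as long as $g\le L-2w$.

Suppose $g$ is regular. For each $i<w/\delta$, the part of $Q$ from $Q[g+i\delta]$ to $Q[g+(i+1)\delta]$ has length at most $2\delta$ and stays in the layer between the corresponding cycles. So $Q[g+i\delta]\in\Phi^i(I)$ for all $i\le w/\delta$. The part from $Q[g]$ to $Q[g+w]$ also stays in its layer and has length at most $2w$, so it does not end in a hole. We can therefore make an ordinary move to an arc containing $Q[g+w]$. Moreover, $\Phi^{s/\delta}(I)$ contains both $Q[g+s]$ and $\Gamma_{Q[g]}(g+s)$. So if
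\begin{equation}\label{eq:switch}
\Gamma_{Q[g]}(g+w)\ne\Gamma_{Q[g+s]}(g+w),
\end{equation}
then $V$ occurs and the move has weight $1+\kappa$.

Suppose $g$ is irregular. Then $Q[g+w]$ is within $2w+e_g$ of $z=\Gamma_{Q[g]}(g+w)$ in the layer between $\cC_0$ and $\cC_{g+w}$. By Step~4, there is a jump to a cell containing $Q[g+w]$ with weight at least $\eta N^{-24}(2+e_g/w)^{-8}$.

Among the $g\equiv g_0\pmod w$, let $J$ be the number that are irregular, and $J'$ the number that are regular and satisfy \eqref{eq:switch}. The $e_g$ in this class sum to at most $\exc(Q)$. Taking logarithms in \eqref{eq:weight} therefore gives
\[
J+J'\le C\big(N+\eta L/w+J\log(N/\eta)+\exc(Q)/w\big).
\]
Sum over the offsets and use \eqref{eq:irregular}. This bounds the number of $g\le L-2w$ satisfying \eqref{eq:switch}. With $t=g+w$, at most $w$ values of $t$ remain, and the proposition follows.
\end{proof}

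For $h\ge1$, let $\cG_h(u,v)$ be the set of leftmost geodesics that start at a vertex $\Gamma_y(g+h)$, where $g\le L-h$ is a multiple of $h$ and $y\in\cC_g$. For each $g$, there are at most as many such vertices as $h$-tall edges of $\cC_g$. So Lemma~\ref{lem:regular}(ii) gives
\begin{equation}\label{eq:few}
|\cG_h(u,v)|\le N^2(L/h)^3.
\end{equation}

\begin{corollary}\label{cor:follow}
Assume the conclusion of Prop.~\ref{prop:switch}. Let $N\le\rho\le h$ and $\eta\in[1/\rho,1]$ be powers of two, and let $Q$ be a path from $v$ to $u$. Then for all but
\begin{equation}\label{eq:follow}
C\log(4h/\rho)\Big(\eta L+\frac{\log(N/\eta)}\eta\exc(Q)\Big)+ChN
\end{equation}
values of $t\in[0,L]$, some $\Gamma\in\cG_h(u,v)$ satisfies $d(Q[t],\Gamma(t))\le2\rho$.
\end{corollary}
\begin{proof}
Apply Prop.~\ref{prop:switch} with $s=\rho,2\rho,\dots,2h$. Outside a set of size \eqref{eq:follow}, we have $4h\le t\le L-\rho$, and the leftmost geodesics from $Q[t+\rho-4h]$ and from $Q[t]$ agree at time $t+\rho$. The former is then within $2\rho$ of $Q[t]$ at time $t$. It starts no later than $t-3h$, so by time $t$ it coincides with a member of $\cG_h(u,v)$.
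\end{proof}

\subsection{Construction of the highways}
Assume the conclusions of Prop.~\ref{prop:packing}, Lemma~\ref{lem:regular} and Prop.~\ref{prop:switch}, which hold together with high probability. Let $M$ be the least integer with $2^M\ge N^{1000}$.

For each scale $k>m$, put $r=2^k$ and $R=2^Mr$. Choose a maximal set $\mathcal N_k$ of vertices at pairwise distances at least $R/N^2$, and a power of two $h_k\in[R/N^3,2R/N^3]$. Let $\cH_k$ be the union of the sets $\cG_{h_k}(u,v)$ over distinct $u,v\in\mathcal N_k$ with $d(u,v)\le2R$. Our highway system lists the members of all the $\cH_k$, in decreasing order of $k$.

Members of $\cH_k$ have length at most $2R$. One that meets $B(z,2R)$ comes from a pair $u,v\in B(z,6R)$, and there are at most $CN^{34}$ such pairs by Prop.~\ref{prop:packing}. By \eqref{eq:few}, the ball $B(z,2R)$ meets at most $CN^{45}$ members of $\cH_k$. The same bound holds at each larger scale, so
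\begin{equation}\label{eq:relevant}
B(z,2R)\text{ meets at most $N^{47}$ members of }\textstyle\bigcup_{l\ge k}\cH_l.
\end{equation}

Fix $k>m$ and a path $Q$ of length at most $R$, and put $\rho=r/16$. Note that $\rho\ge2^{m-4}$ exceeds any fixed power of $N$. We verify \eqref{eq:hyp} in three steps.

\emph{Step 1: $Q$ is usually near a highway.} Extend $Q$ at each end by at most $R/N^2$ steps, to a path $Q^+$ from some $v\in\mathcal N_k$ to some $u\in\mathcal N_k$. Then $d(u,v)\le2R$ and $\exc(Q^+)\le\exc(Q)+4R/N^2$. If $u\ne v$, apply Corollary~\ref{cor:follow} to $Q^+$ with $h=h_k$ and with $\eta$ within a factor $2$ of $C'\Lambda^2\ve$. Both logarithms in \eqref{eq:follow} are $O(\Lambda)$. So for a large enough constant $C'$, the coefficient of $\exc(Q^+)$ is at most $1/(4\ve)$. Adding the surplus vertices of $Q^+$, we obtain
\begin{equation}\label{eq:near}
\#\{i:d(Q_i,P)>r/2\text{ for all }P\in\cH_k\}\le C\Lambda^3\ve R+\exc(Q)/(2\ve).
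\end{equation}
If $u=v$ this is trivial, since then $|Q|\le\exc(Q^+)$.

\emph{Step 2: two geodesics rarely run side by side.} We claim that for any geodesics $P,P'$ with $|P|\le2R$,
\begin{equation}\label{eq:forks}
\#\{x\in P:r/4<d(x,P')\le72r\}\le R/N^{100}.
\end{equation}
Now let $v$ and $u$ be the first and last vertices of $P$ within $72r$ of $P'$. We may assume that they exist, are distinct, and are the endpoints of $P$. Choose $v',u'\in P'$ within $72r$ of $v,u$. Let $\tilde P$ go from $v$ to $v'$ along a geodesic, then along $P'$ to $u'$, and then along a geodesic to $u$. Its excess is at most $288r$.

Suppose that $P[t]$ is counted in \eqref{eq:forks} and $300r\le t\le L-300r$. Then $\tilde P[t]$ lies on $P'$ between $v'$ and $u'$, and $|d(v',\tilde P[t])-t|\le288r$. Choose $x'\in P'$ within $72r$ of $P[t]$. Both $d(x',v')$ and $d(x',u')$ are at most $L-156r<d(v',u')$, so $x'$ also lies between $v'$ and $u'$. Since $|d(v',x')-t|\le144r$, we conclude that
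\begin{equation}\label{eq:side}
4\rho<d(P[t],\tilde P[t])\le504r.
\end{equation}

Apply Corollary~\ref{cor:follow} to $P$ and to $\tilde P$, with $h$ and $\eta$ within a factor $2$ of $R/N^{102}$ and $N^{-101}$ respectively. Recall that $r\le R/N^{1000}$. For all but $C\Lambda R/N^{101}$ values of $t$, there are $\Gamma,\Gamma'\in\cG_h(u,v)$ that are within $2\rho$ of $P[t]$ and $\tilde P[t]$ respectively at time $t$. Then \eqref{eq:side} forces $0<d(\Gamma(t),\Gamma'(t))\le505r$. By \eqref{eq:few} there are at most $CN^{616}$ pairs $\Gamma,\Gamma'$, so by Lemma~\ref{lem:regular}(iii) this happens for at most $CrN^{619}$ values of $t$. The left side of \eqref{eq:forks} is thus at most $600r+C\Lambda R/N^{101}+CrN^{619}$, which proves the claim.

Call $x\in P$ a \emph{fork} of $(P,P')$ if $r/2<d(x,P')\le71r$. Every vertex of $P$ within $r/4$ of a fork is counted in \eqref{eq:forks}. Taking a maximal $r$-separated set of forks, we see that the forks are covered by at most $1+4R/(rN^{100})$ balls of radius $r$.

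\emph{Step 3: conclusion.} Suppose that $Q_i$ is within $r/2$ of a vertex $x$ of some $P\in\cH_k$, but is not $r$-smooth. The first highway $P'$ meeting $B(Q_i,70r)$ comes no later than $P$, so it belongs to $\bigcup_{l\ge k}\cH_l$. It misses $B(Q_i,r)$, so $x$ is a fork of $(P,P')$. Both highways meet $B(Q_0,2R)$, so by \eqref{eq:relevant} there are at most $N^{94}$ possible pairs $(P,P')$. All such $Q_i$ therefore lie in a union of at most $CR/(rN^6)$ balls of radius $2r$.

On this union, the distance to the last vertex of $Q$ takes at most $CR/N^6$ values. Apart from $\exc(Q)$ surplus vertices, the vertices of $Q$ are at distinct distances from its last vertex. So there are at most $CR/N^6+\exc(Q)$ such indices $i$. Together with \eqref{eq:near}, this proves \eqref{eq:hyp} with an absolute constant $A$.

By Prop.~\ref{prop:criterion}, we have $\Dis(\cT_n)\le CN^{1/4}\Lambda$ with high probability, which proves Theorem~\ref{thm:main}.\qed

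\end{document}
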